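# Hyperbolic hypersurfaces in $\mathbb RP^4$ and Hadamard's theorem in indefinite signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the closed connected hypersurfaces of $\mathbb RP^4$ with everywhere nondegenerate second fundamental form. Each is either isotopic to a quadric or diffeomorphic to the manifold of flags in $\mathbb R^3$, and its projective dual is embedded. For unknotted hypersurfaces of any dimension and signature we prove that the dual is embedded and that a homological form of the Arnold hypothesis holds.

## Introduction

**Hyperbolic hypersurfaces and the Arnold hypothesis.** All hypersurfaces in this paper are smooth, closed, connected and embedded. If the second fundamental form of $B\subset\mathbb RP^n$ is definite, Hadamard's theorem says that $B$ bounds a convex body (see [CW, Ar]). In particular, $B$ is isotopic to a quadric and no hyperplane touches it twice.

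Call $B$ *hyperbolic of signature $(k,l)$* if this form has $k\ge1$ positive and $l\ge1$ negative squares at every point, where $k+l=n-1$. Arnold [Ar] proposed the following counterpart of Hadamard's theorem.

**Arnold hypothesis.** *If a hyperbolic hypersurface of signature $(k,l)$ bounds a domain, then it separates two projective subspaces of dimensions $k$ and $l$.*

Khovanskii and Novikov proved this for $L$-convex-concave sets in $\mathbb RP^3$ [KN1, KN2]. They also proved an affine version for hypersurfaces asymptotic to a quadratic cone [KN3]. Both results prescribe part of the global shape in advance.

For an arbitrary hyperbolic hypersurface two more basic questions arise. What is its topology? (Gromov [Gr] asks this for hypersurfaces of spheres.) Is its dual hypersurface embedded, as it is in the duality of [KN1]? The following classical example shows that quadrics are not the only possibility.

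**Example** (Cartan [Ca]; see also [LR]). Regard $S^4$ as the set of traceless symmetric $3\times3$ matrices of norm one. Let $N$ be the $SO(3)$-orbit of a matrix with distinct nonzero eigenvalues $\lambda_1,\lambda_2,\lambda_3$. This is the flag manifold $S^3/Q_8$, where $Q_8$ is the quaternion group. Up to a common factor, its principal curvatures are
$$\frac{\lambda_1}{\lambda_2-\lambda_3},\qquad\frac{\lambda_2}{\lambda_3-\lambda_1},\qquad\frac{\lambda_3}{\lambda_1-\lambda_2}.$$
They are nonzero and take both signs. The determinant is a nonzero constant on $N$, so $N$ projects to an embedded hyperbolic hypersurface of $\mathbb RP^4$. One of its sides lifts to $S^4$ and hence contains no line, nor even a noncontractible loop.

**The four-dimensional case.** Our main result says that in $\mathbb RP^4$ there are no other topological types.

**Theorem A.** *Let $B\subset\mathbb RP^4$ be a hyperbolic hypersurface.*

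1. *If $B$ contains a loop that is noncontractible in $\mathbb RP^4$, then $B$ is smoothly isotopic to the quadric $x_0^2+x_1^2=x_2^2+x_3^2+x_4^2$.*
2. *Otherwise $B$ is diffeomorphic to $S^3/Q_8$.*

*In both cases no hyperplane is tangent to $B$ at two points.*

Together with the convex case this gives exactly three types. They correspond to Cartan's three families of hypersurfaces of $S^4$ with *constant* principal curvatures, although we assume only that the curvatures do not vanish. In particular, up to isotopy the Arnold hypothesis holds in $\mathbb RP^4$ except for hypersurfaces diffeomorphic to the flag manifold.

**Duality in any dimension.** Call a two-sided hypersurface $B\subset\mathbb RP^n$ *unknotted* if its preimage $N\subset S^n$ is connected and $\pi_1(N)$ maps onto the fundamental groups of both sides of $N$. This holds if $N$ is simply connected, by van Kampen's theorem, or if $N$ is connected and minimal [La]. It also holds for the isoparametric hypersurfaces with four or six principal curvatures, which are hyperbolic and are not quadrics.

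**Theorem B.** *Let $B\subset\mathbb RP^n$ be an unknotted hyperbolic hypersurface of signature $(k,l)$.*

1. *No hyperplane is tangent to $B$ at two points, so the dual hypersurface is embedded.*
2. *The two sides of $N$ contain mod $2$ cycles of dimensions $k$ and $l$ with nonzero linking number.*
3. *If $k=l$, the mod $2$ Poincaré polynomial of $N$ is divisible by $1+t^k$.*

We do not know whether unknottedness can be dropped for $n>4$. In the second case of Theorem A we determine the diffeomorphism type but not the isotopy class. The isotopy in the first case is not claimed to preserve hyperbolicity.

**Sketch of the proof and plan of the paper.** To each point $x\in S^n$ we attach a *polar region* in $N$, bounded by the points whose tangent hyperplanes pass through $x$. Since $B$ is embedded, these regions have at most three generic topological types (§1). Their cohomology forms a topological Radon transform, in the spirit of [KS].

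In §2 a count of Betti numbers shows that, for unknotted $B$, the homology of every polar region injects into that of $N$. In §3 we deduce Theorem B from this property.

In dimension four, unknottedness is replaced by integration with respect to the Euler characteristic [Vi], which is also the tool behind Arnold's formula for surfaces (see [KN3]). It gives the same injectivity provided that one side of $N$ has nonzero first homology (§4). In §5 we show that this is always so. In §6 we cut that side into two handlebodies and prove Theorem A.

## §1. Polar regions

**Notation.** Let $B$ be a two-sided hyperbolic hypersurface and $N$ a connected component of its preimage in the unit sphere $S=S^n$. Let $\nu:N\to S$ be a unit normal field for which the second fundamental form $\mathrm{II}=\langle d^2p,\nu\rangle$ has $k$ positive squares. Nondegeneracy means that $\nu$ is an immersion.

The hypersurface $N$ bounds two closed domains $U$ and $V$, with $\nu$ pointing into $V$. There are two cases.

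- In the *symmetric* case $N=-N$. Then $U=-U$ and $\nu(-p)=-\nu(p)$.
- In the *split* case $N\cap(-N)=\emptyset$. Then $N$ is diffeomorphic to $B$.

The symmetric case occurs exactly when $B$ contains a loop that is noncontractible in $\mathbb RP^n$.

For $p\in N$, let $p^+\in V$ and $p^-\in U$ be the points at a small distance $\varepsilon$ from $p$ along the normal. Coefficients lie in a field unless stated otherwise, and $b(X)$ is the sum of the Betti numbers of $X$. By Alexander duality, $b(U)=b(V)=b(N)/2$.

We will use the following consequence of Poincaré duality. For a compact neighborhood retract $K\subset N$, the images of $H_*(K)$ and $H_*(N\setminus K)$ in $H_*(N)$ are each other's annihilators under the intersection pairing.

**Definition.** For $x\in S$ put $h_x(q)=\langle x,\nu(q)\rangle$. The *polar region* of $x$ is
$$Z_x=\{q\in N:\ h_x(q)\ge0\}.$$
The hypersurfaces $N$ and $-N$ are the *walls*. The components of the complement of their union are the *chambers*.

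**Proposition 1.** *Fix $x_0\in S$ and put $Z^0=\{h_{x_0}\ge\delta\}$, with $\delta>0$ small. For $x$ near $x_0$, the region $Z_x$ is obtained from $Z^0$, up to homotopy, by attaching only the following cells:*

1. *a $k$-cell near $x_0$, if $x_0\in N$ and $x\in V$;*
2. *an $l$-cell near $-x_0$, if $x_0\in-N$ and $x\in-U$.*

*Moreover, $Z_x\ne N$ for every $x$.*

*Proof.* A point $q$ is critical for $h_x$ exactly when $x=a\nu(q)+cq$. The critical value is $a$, and the Hessian is $-a\langle d\nu,d\nu\rangle+c\,\mathrm{II}$. For $a\ge0$ this form is not positive semidefinite. So the minimum of $h_x$ is negative, and $Z_x\ne N$.

Critical points on the zero level of $h_{x_0}$ occur only at $q=\pm x_0$, and the Hessian there is $\pm\mathrm{II}$. As $x$ varies, the corresponding critical value vanishes along the wall and has differential $\langle dx,\nu(q)\rangle$. It is therefore nonnegative exactly for $x\in V$ in the first case, and for $x\in-U$ in the second. The claim follows by Morse theory for superlevel sets, q.e.d.

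For $x$ off the walls, $Z_x$ and $Z_{-x}$ are complementary domains with a common smooth boundary $F_x$. They form locally trivial bundles over each chamber.

**Cohomology sheaves.** Put $T=\{(x,q):q\in Z_x\}$. The projection $e:T\to N$ is a disc bundle. Let $\mathcal H^j$ be the $j$-th direct image of the constant sheaf under $T\to S$. Its stalk at $x$ is $H^j(Z_x)$, and there is a Leray spectral sequence
$$E_2^{i,j}=H^i(S,\mathcal H^j)\Longrightarrow H^{i+j}(N).\tag{1}$$
Since $Z_x\neq N$, we have $\mathcal H^j=0$ for $j\ge n-1$.

The sheaves $\mathcal H^j$ are locally constant on walls and on chambers. A stalk on a wall has a *specialization map* $r$ to the nearby stalks on either side. In terms of Proposition 1, it is the restriction to a subcomplex.

Call $\dim\ker r+\dim\operatorname{coker}r$ the *defect* on that side. Summed over $j$, the defect equals one on the side $U$ of $N$, where the $k$-cell disappears. It also equals one on the side $-V$ of $-N$, where the $l$-cell disappears. There are no other defects. A sheaf without defects is locally constant on $S$, hence constant.

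## §2. Tightness

The next definition is modelled on Kuiper's [Ku].

**Definition.** The polar regions are *tight* over a field if $H_*(Z_x)\to H_*(N)$ is injective for all $x\in S$, including the points of the walls.

**A count of Betti numbers.** In this section the field is $\mathbb F=\mathbb F_2$, and $\mathbb F_D$ is the constant sheaf on $D$ extended by zero. For a constructible sheaf $\mathcal H$ put
$$\beta(\mathcal H)=\dim H^*(S,\mathcal H)-2\dim H^n(S,\mathcal H).$$
If $D$ is a closed domain bounded by a wall, then
$$\beta(\mathbb F_S)=0,\qquad\beta(\mathbb F_D)=\tfrac12b(N),\qquad\beta(\mathbb F_{\operatorname{int}D})=\tfrac12b(N)-2,\qquad\beta(\mathbb F_N)=b(N).\tag{2}$$
An exact sequence $0\to\mathcal H'\to\mathcal H\to\mathcal H''\to0$ gives
$$\beta(\mathcal H)=\beta(\mathcal H')+\beta(\mathcal H'')-2\sum_{i\le n-2}\operatorname{rank}\big(H^i(\mathcal H'')\to H^{i+1}(\mathcal H')\big).\tag{3}$$
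Since $\dim N<n$, the whole column $i=n$ of (1) is killed by incoming differentials. Therefore
$$\sum_j\beta(\mathcal H^j)\ge b(N),\tag{4}$$
and equality holds only if all nonzero differentials end in that column.

**Proposition 2** (removal of a defect). *Let a wall $\Sigma$ bound closed domains $D$ and $D'$, with $\pi_1(\Sigma)\to\pi_1(D)$ onto. Let $\mathcal H$ be locally constant on $\Sigma$ and on $S\setminus\Sigma$. Suppose that its specialization maps $r,r'$ towards $D,D'$ each have defect at most one.*

1. *If $\operatorname{coker}r\ne0$, then $\mathcal H$ maps onto $\mathbb F_{\operatorname{int}D}$.*
2. *If $\ker r'\ne0$, then $\mathcal H$ contains $\mathbb F_D$ or $\mathbb F_\Sigma$. The latter occurs only when $\ker r'=\ker r$.*

*Passing to the kernel, respectively the quotient, removes the defect in question. It leaves the other defect unchanged, except that dividing by $\mathbb F_\Sigma$ removes both.*

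*Proof.* In case 1 there is a unique nonzero functional vanishing on the image of $r$. It is invariant under $\pi_1(\Sigma)$, hence under $\pi_1(D)$, and it defines the surjection.

In case 2 the unique nonzero vector $s\in\ker r'$ is a section over $\Sigma$. The vector $r(s)$ is invariant under $\pi_1(D)$, so it extends over $\operatorname{int}D$. Extending by zero on $\operatorname{int}D'$ gives a global section, which generates the required subsheaf.

The last claim follows from the snake lemma, q.e.d.

**Proposition 3.** *If $B$ is unknotted, its polar regions are tight over $\mathbb F_2$. If also $k=l$, then $1+t^k$ divides the Poincaré polynomial $P_N$.*

*Proof.* Remove both defects by Proposition 2. The sheaves $\mathcal H^j$ are then built by extensions from constant sheaves and, in total, either one copy of $\mathbb F_N$ or two sheaves of the form $\mathbb F_D$ or $\mathbb F_{\operatorname{int}D}$. By (2) and (3), $\sum\beta(\mathcal H^j)\le b(N)$. Comparison with (4) shows that:

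- no sheaf $\mathbb F_{\operatorname{int}D}$ occurs;
- the connecting maps in (3) vanish;
- all nonzero differentials of (1) end in column $n$.

By the first two facts, each $\mathcal H^j$ is generated by its global sections. A differential from column $0$ to column $n$ would start in a row $j\ge n-1$, and these rows vanish. So $H^j(N)\to H^0(S,\mathcal H^j)$ is onto. Hence $H^j(N)\to H^j(Z_x)$ is onto for all $x$, which is tightness.

Now let $k=l$. The nonconstant factors lie in row $k$. Let $C(t)$ count the constant factors by rows. The top class of each constant factor cancels a class of total degree one less, and nothing else cancels. Thus
$$P_N=(1-t^{2k})\,C+t^kR,$$
where $R=P_N$ or $R=P_U+P_V=P_N+1-t^{2k}$. In both cases $1-t^{2k}$ divides $(1-t^k)P_N$, q.e.d.

## §3. Linked cycles and duality

In this section the field is arbitrary, and $N$ may be symmetric or split. For $q\in N$ put $g_q(p)=\langle p,\nu(q)\rangle$, so that $g_q(p)=h_p(q)$. The zero set of $g_q$ on $N$ is the section of $N$ by its tangent hyperplane at $q$. The next proposition carries information from polar regions to these sections.

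**Proposition 4.** *Suppose that the polar regions are tight. Then there are classes $\sigma\in H_k(N)$ and $\sigma'\in H_l(N)$ with $\sigma\cdot\sigma'\ne0$ such that, for every $q\in N$, the class $\sigma$ is represented in $\{g_q>0\}\cup\{q\}$ and $\sigma'$ is represented in $\{g_q<0\}\cup\{q\}$.*

*Proof. First step: cycles in the polar regions of one point.* Fix $p_0\in N$. By Proposition 1, $Z_{-p_0}$ is obtained from $Z_{-p_0^+}$ by attaching an $l$-cell. The homology of both regions injects into $H_*(N)$, so this cell enlarges the image in $H_l(N)$.

Passing to complements, we see that $H_k(Z_{p_0^+})$ has a larger image than $H_k(\{h_{p_0}>0\})$. These two sets differ by the $k$-cell at $p_0$. So that cell is part of a cycle $c$ in $\{h_{p_0}>0\}\cup\{p_0\}$.

The same argument for $Z_{p_0}$ and $Z_{p_0^-}$ completes the $l$-cell at $p_0$ to a cycle $c'$ in $\{h_{p_0}<0\}\cup\{p_0\}$. The two cycles meet only at $p_0$, transversally. Hence $c\cdot c'=\pm1$.

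*Second step: classes on $N\times N$.* Choose a tubular neighborhood $W$ of the diagonal so thin that each slice $W_q=\{p:(p,q)\in W\}$ is relatively compact in a round Morse chart of $g_q$ at $q$. Let $\psi$ be a smooth function equal to $1$ near the diagonal and to $-1$ outside $W$. For small $\eta>0$ put
$$P=\{(p,q):h_p(q)+\eta\psi>0\},\qquad P'=\{(p,q):-h_p(q)+\eta\psi>0\}.$$
Then $P\cap P'\subset W$, and the fibers of $P$ and $P'$ over $p_0$ contain $c$ and $c'$.

Deform $\psi$ linearly to $\langle\nu(p),\nu(q)\rangle$. This does not change its values $\pm1$ at the critical points $q=\pm p$ of the zero level of $h_p$. So zero remains a regular value on every slice $\{p\}\times N$. Consequently the complement $Q$ of $P$ is a fiber bundle over the first factor, with fibers isotopic to polar regions.

By tightness there are homogeneous classes $s_i\in H^*(N)$ which restrict to a basis of the cohomology of a fiber. Let $s\in H^l(N)$ be Poincaré dual to $c$. It vanishes on the fiber of $Q$ over $p_0$. By the Leray–Hirsch theorem there are classes $a_i$ of positive degree such that
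$$\gamma=1\otimes s-\sum a_i\otimes s_i\in H^l(N\times N)$$
vanishes on $Q$. Thus $\gamma$ comes from $H_c^l(P)$ and restricts to $s$ on $\{p_0\}\times N$. In the same way $c'$ gives a class $\gamma'$ which comes from $H^k_c(P')$.

The product $\gamma\gamma'$ comes from $H_c^{n-1}(W)$, so it is a multiple of the class of the diagonal. Restriction to $\{p_0\}\times N$ shows that the multiple is $\pm1$.

*Third step: the other projection.* Restrict $\gamma$ and $\gamma'$ to $N\times\{q\}$. The resulting classes do not depend on $q$, and their product is nonzero. Let $\sigma$ and $\sigma'$ be their Poincaré duals. They are represented in $\{g_q>0\}\cup W_q$ and $\{g_q<0\}\cup W_q$ respectively.

In the Morse chart, $g_q=|u|^2-|v|^2$. Contracting $v$, with a cutoff equal to one on $W_q$, moves the first set into $\{g_q>0\}\cup\{q\}$. Contracting $u$ moves the second into $\{g_q<0\}\cup\{q\}$, q.e.d.

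**Corollary.** *If the polar regions are tight, then $\nu:N\to S$ is injective. Moreover, $\sigma$ pushed into $U$ and $\sigma'$ pushed into $V$ have nonzero linking number.*

*Proof.* Suppose that $\nu(q_1)=\nu(q_2)$ with $q_1\ne q_2$, and write $g=g_{q_1}=g_{q_2}$. Then $\sigma$ and $\sigma'$ are represented in the disjoint sets $\{g>0\}\cup\{q_1\}$ and $\{g<0\}\cup\{q_2\}$. This contradicts $\sigma\cdot\sigma'\ne0$.

For the second claim, denote the pushes along $\pm\nu$ by superscripts. Then
$$\sigma\cdot\sigma'=\pm\big(\operatorname{lk}(\sigma^-,\sigma'^+)-\operatorname{lk}(\sigma^+,\sigma'^-)\big).$$
For the representatives in Proposition 4, the cycles $\sigma^+$ and $\sigma'^-$ lie in opposite open hemispheres. So the second term vanishes, q.e.d.

*Proof of Theorem B.* Apply Proposition 3 and the Corollary. The map $\nu$ is odd and injective, so it induces an injective map from $B$ to the dual projective space, q.e.d.

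## §4. Polar regions in dimension four

From now on $n=4$, and $B$ is an arbitrary hyperbolic hypersurface. It is two-sided, because exactly one of the two normals at each point gives $(k,l)=(1,2)$. We choose this normal. Then $U$ is convex in two directions at each boundary point.

**The chambers.** The next proof is Frankel's argument [Fr].

**Proposition 5.** *The map $\pi_1(N)\to\pi_1(U)$ is onto. In the split case $U\cap(-U)=\emptyset$.*

*Proof.* If the first claim fails, the universal cover of $U$ has disconnected boundary. If the second fails, then $-N\subset U$, and the region between $N$ and $-N$ lies in $U\cap(-U)$.

In either space take a shortest path joining two different boundary components. It is a geodesic of some length $d$, normal to the boundary at both ends. At each end $\mathrm{II}$ is negative definite on a plane in a three-dimensional space. After parallel transport the two planes share a unit vector $v$. The second variation of length along $v$ is
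$$-d+\mathrm{II}_1(v,v)+\mathrm{II}_2(v,v)<0,$$
a contradiction, q.e.d.

So the chambers are $\operatorname{int}U$, $-\operatorname{int}U$ and $O=S\setminus(U\cup-U)$. In the symmetric case the first two coincide.

By Proposition 1, every polar region is obtained from a polar region over $O$ by deleting a $1$-cell, attaching a $2$-cell, both, or neither. The $1$-cell is deleted over $\operatorname{int}U$, and the $2$-cell is attached over $-U$.

**Proposition 6.** *All polar regions are connected, and all the maps $H_2(Z_x)\to H_2(N)$ are injective.*

*Proof.* For $x$ off the walls, duality gives $H^0(Z_x)\cong H_3(N,Z_{-x})$. Hence
$$b_0(Z_x)=1+\dim\ker\big(H_2(Z_{-x})\to H_2(N)\big).\tag{5}$$

Suppose that the $1$-cell joins two components, and work over $\mathbb F_2$. By (5), the $2$-cell then increases $b_2$. So the two defects lie in $\mathcal H^0$ and $\mathcal H^2$, and $\mathcal H^1$ is constant. By Propositions 2 and 5, $\mathcal H^0$ maps onto $\mathbb F_{\operatorname{int}U}$ with constant kernel, and $\mathcal H^2$ contains $\mathbb F_{-U}$ with constant quotient. Now (2) and (3) give $\sum\beta(\mathcal H^j)\le b(N)-2$, contrary to (4).

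Thus $\mathcal H^0$ is constant. It has rank one because $T$ is connected. The claim about $H_2$ follows from (5) for $x$ off the walls. A region over a wall differs from some nearby region by at most a $1$-cell, so the claim holds there too, q.e.d.

**Euler characteristic of the polar regions.**

**Proposition 7.** *Let $x\in O$. Over every field, $H_1(Z_x)\to H_1(N)$ is onto, $H_2(Z_x)=0$, and*
$$b_1(Z_x)=1+\chi(U)=b_1(N)+2-2b_1(U).\tag{6}$$

*Proof.* Since $\mathcal H^0$ is constant, (1) gives
$$H^1(N)\cong H^0(S,\mathcal H^1).\tag{7}$$
The specialization maps of $\mathcal H^1$ towards $O$ are injective. So a section that vanishes on $O$ vanishes on the walls, and then everywhere. This proves the first claim.

By duality, $H_2(Z_{-x})$ has zero image in $H_2(N)$. It is therefore zero by Proposition 6. As $O=-O$, this proves the second claim.

Now integrate $\chi(Z_y)$ over $y\in S$ with respect to the Euler characteristic. The result is $\chi(T)=\chi(N)=0$. The walls contribute nothing, since their Euler characteristic is zero. Deleting the $1$-cell and attaching the $2$-cell each raise $\chi$ by one. So
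$$0=\chi(S)\chi(Z_x)+\chi(U)+\chi(-U),$$
which gives $\chi(Z_x)=-\chi(U)$. This is the first equality in (6). The second follows from $\chi(U)=1-b_1(U)+b_2(U)$ and $b_1(N)=b_1(U)+b_2(U)$, q.e.d.

**Corollary.** *Over every field $b_1(U)\le1$. If $b_1(U)=1$, the polar regions are tight over that field.*

*Proof.* The inequality follows from (6) and surjectivity. If $b_1(U)=1$, then $H_1(Z_x)\to H_1(N)$ is bijective for $x\in O$. Its injectivity survives deleting a $1$-cell and attaching a $2$-cell inside $N$. Proposition 6 covers the other degrees, q.e.d.

**A double section.** Let $T_U$ and $X_U$ be the bundles over $\operatorname{int}U$ with fibers $Z_x$ and $F_x$.

For $x=p^-$, the function $h_x$ is close to $-\varepsilon+\frac12\mathrm{II}$ near $p$. So it has exactly two zeros near $p$ on the geodesic of $N$ through $p$ in the positive principal direction. As $p$ varies, these zeros form a double covering $N'\to N$ and define a map $N'\to X_U$. The composition of this map with $e$ is homotopic to the covering. We obtain the following.

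**Proposition 8.** *The map $e^*$ embeds $H^*(N;\mathbb Q)$ into the rational cohomology of $X_U$, and hence into that of $T_U$. If $X_U$ is connected, the image of $\pi_1(X_U)$ in $\pi_1(N)$ has index at most two.*

## §5. The first homology of $U$

In this section the coefficients are rational unless stated otherwise. Note that if $x$ is off the walls and $H_2(Z_x)=0$, then $F_x$ is connected and has genus $b_1(Z_x)$.

**Proposition 9.** *Let $Y$ be a connected manifold of finite type with $H^1(Y)=0$, and let $\varphi$ map $Y$ into a chamber. Suppose that, for $x\in\varphi(Y)$:*

1. *$H_2(Z_{\pm x})=0$;*
2. *$\pi_1(Y)$ acts trivially on $H^1(Z_{\pm x})$;*
3. *$F_x$ is not a torus.*

*Then $H^2(N)$ pulls back to zero on the bundles $T_\pm=\{(y,q):q\in Z_{\pm\varphi(y)}\}$.*

*Proof.* By the Serre spectral sequence, the maps $H^2(Y)\to H^2(T_\pm)$ are onto. Take a nonzero $z\in H^2(N)$, and choose $u_\pm\in H^2(Y)$ so that $1\otimes z-u_\pm\otimes1$ vanishes on $T_\pm$.

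Since $T_+\cup T_-=Y\times N$, the product of these two classes is zero. Its component in $H^2(Y)\otimes H^2(N)$ gives $u_++u_-=0$.

On the oriented surface bundle $T_+\cap T_-$, the classes $u_+$ and $u_-$ have the same pullback. This pullback is injective, because the vertical Euler class has fiber integral $\chi(F_x)\ne0$. So $u_+=u_-=0$, q.e.d.

**Proposition 10.** $H_1(U;\mathbb Z)\ne0$.

*Proof.* Assume the contrary. Then $\pi_1(U)$ is perfect and $H_1(N;\mathbb Z)\cong H^2(U;\mathbb Z)\cong\mathbb Z^m$ for some $m$. We have $\chi(U)=m+1$, so by (6) the surfaces $F_x$ over $O$ have genus $m+2$. In the symmetric case $m$ is odd, since $U$ has a free involution.

*First step: the surfaces over $U$ are tori.* Let $x\in\operatorname{int}U$. A class of $H^1(N)$ that vanishes on $Z_x$ also vanishes on $T_U$, because $H^1(U)=0$. By Proposition 8 it is zero. So $H_1(Z_x)\to H_1(N)$ is onto, and $H_2(Z_{-x})=0$ as in Proposition 7.

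Also $H_2(Z_x)=0$. In the symmetric case this is the same statement applied to $-x$. In the split case $Z_x$ is a region over $O$ with a $1$-cell deleted. Counting Euler characteristics, we find that $b_1(Z_{\pm x})$ equals $m$ in the symmetric case and $m+1$ in the split case.

Thus $H^1(N)$ is a subspace of $H^1(Z_{\pm x})$ of codimension at most one. (For $-x$ in the split case, injectivity follows from Proposition 7.) The monodromy fixes this subspace pointwise, so the monodromy group is solvable. Being a quotient of a perfect group, it is trivial.

Apply Propositions 8 and 9 with $Y=\operatorname{int}U$. They show that either $F_x$ is a torus or $m=0$. Hence $m=1$ in the symmetric case and $m=0$ in the split case. In both cases $F_x$ is a torus.

*Second step: $G=\pi_1(N)$ is abelian.* Let $K\subset G$ be the image of the fundamental group of a region over $O$. The regions $Z_{p^+}$ form a bundle over $N$ with the section $p\mapsto p$. The fundamental group of its total space maps onto $G$, so $K$ is normal.

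The loops of every polar region lie in $K$. Hence the covering of $T$ with group $G/K$ is trivial on every fiber of the proper map $T\to S$. These fibers are connected, so the covering is induced from $S$. Therefore $K=G$.

Next, $\pi_1(T_U)$ maps onto $G$. In the symmetric case this follows from the section $-p\in Z_{p^-}$. In the split case it follows from Proposition 8, because $G$ is perfect and has no subgroup of index two.

So for $x\in\operatorname{int}U$ the image $K'$ of $\pi_1(Z_x)$ is normal in $G$, and $G/K'$ is a quotient of the perfect group $\pi_1(U)$. This quotient is also cyclic, since $K=G$ and the $1$-cell adds only one generator. Hence $K'=G$.

The group $\pi_1(Z_{-x})$ also maps onto $G$: by the same statement in the symmetric case, and because $K=G$ in the split case. So both sides of the torus $F_x$ have connected preimages in the universal cover of $N$. By the Mayer–Vietoris sequence, the preimage of $F_x$ is connected too. Thus $\pi_1(F_x)$ maps onto $G$, and $G\cong\mathbb Z^m$.

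*Third step: the symmetric case.* Here $G=\mathbb Z$, so by Hopf's theorem $H_2(N;\mathbb Z)=\mathbb Z$ is generated by a map $f:S^2\to N$. Put $\varphi(y)=f(y)^+\in O$. The surfaces over $O$ have genus three, so Proposition 9 applies with $Y=S^2$. But $f$ is a section of $T_+$, and $f^*\ne0$ on $H^2(N)$. This is a contradiction.

*Fourth step: the split case.* Here $N$ is simply connected. By van Kampen's theorem, so are all three chambers. The sheaf $\mathcal H^1$ is locally constant on each of $-U$, $O\cup N$ and $\operatorname{int}U$, and it has rank one on $-U$. A nonzero section over $-U$ extends by specialization to $O\cup N$, and then to $\operatorname{int}U$. By (7), $H^1(N)\neq0$. This is again a contradiction, q.e.d.

## §6. Sections by hemispheres and the classification

By Proposition 10 and the Corollary in §4, there is a prime field $\mathbb K$ over which $b_1(U)=1$ and the polar regions are tight. So all of §3 applies over $\mathbb K$. In particular, $\nu$ is injective.

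**Sections of $U$.** For $\xi\in S$ put $U_\xi=\{x\in U:\langle x,\xi\rangle\ge0\}$.

**Proposition 11.** *Every $U_\xi$ is homotopy equivalent to a point or a circle. For some $\xi$ with $\xi^\perp$ transverse to $N$, the set $U_\xi$ is a $4$-ball after rounding its corners.*

*Proof.* Apply Morse theory to the superlevel sets of $\langle\cdot,\xi\rangle$ on $U$, as is usual for partially convex domains (compare [Gr]). An interior maximum gives a $0$-handle. A critical point $q$ on the boundary matters only if the gradient points out of $U$, that is, $\xi=a\nu(q)+cq$ with $a>0$.

The critical value there is $c$, and the Hessian on $N$ is $a\,\mathrm{II}-c\langle dq,dq\rangle$. For $c\ge0$ it has at most one positive square. So for generic $\xi$ the set $U_\xi$ is a handlebody with handles of index at most one.

As $\xi$ varies, the homotopy type changes only across the embedded hypersurface $\nu(N)$. For $\xi$ near $\nu(q)$, it is that of $U^0=U\cap\{g_q\ge\delta\}$, either with one $1$-cell attached or with none. Hence every $U_\xi$ is homotopy equivalent to a graph.

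Let $\lambda\in H^1(U;\mathbb K)$ be the linking number with $\sigma'^+$. It vanishes on $U^0$, because $\sigma'^+$ can be taken outside the spherical cap $\{g_q\ge\delta\}$. It does not vanish on $\sigma$, which is represented in $U_{\nu(q)}$. So the $1$-cell does not join components, and it adds exactly the class $\lambda$ to $H^1$.

Let $\mathcal R^j$ be the cohomology sheaves of the family $U_\xi$, whose total space is homotopy equivalent to $U$. We have shown that $\mathcal R^0$ is constant, so all $U_\xi$ are connected. We have also shown that the cokernel of $\lambda:\mathbb K_S\to\mathcal R^1$ is constant.

The Leray spectral sequence has only two rows, so $H^4(S,\mathcal R^1)=H^5(U)=0$. Since $H^4(S,\cdot)$ is right exact, the constant cokernel is zero. Thus $H^1(U_\xi;\mathbb K)$ is spanned by $\lambda$ for every $\xi$. For generic $\xi$ near $\nu(q)$ on the side without the cell, $U_\xi$ is a connected handlebody with no loops, hence a ball, q.e.d.

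**Proposition 12.** $H^2(U;\mathbb Q)=0$.

*Proof.* Let $X=\{(\xi,x,x'):x,x'\in U_\xi\}$, with its projection $\rho:X\to U\times U$. The fiber of $\rho$ is contractible unless $x'=-x$, when it is a $3$-sphere.

The only Leray differential that reaches $H^4(U\times U)$ starts at $H^0$ of this antidiagonal, which is empty or connected. Compare with the same construction over $S\times S$. The image of the differential is restricted from $H^4(S\times S)$, and so it is zero. Hence $\rho^*$ is injective in degree four.

Let $\bar X$ be the quotient of $X$ by the interchange of $x$ and $x'$. Its fiber over $\xi$ is the symmetric square of $U_\xi$. For a point or a circle, the diagonal embedding into the symmetric square is a rational homology equivalence. By the Leray spectral sequence, the same is true for the embedding of the diagonal $\{x=x'\}$ into $\bar X$. So a symmetric rational class on $X$ vanishes if it vanishes on the diagonal.

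For $z\in H^2(U;\mathbb Q)$, the class $\rho^*(z\otimes z)$ is symmetric. Its restriction to the diagonal is the pullback of $z^2\in H^4(U;\mathbb Q)=0$. Therefore $z\otimes z=0$, and $z=0$, q.e.d.

**Proof of Theorem A.** We now have $\chi(U)=1-b_1(U;\mathbb Q)$, and there are two cases.

*The case $b_1(U;\mathbb Q)=1$.* By (6), the regions over $O$ have the rational homology of a circle. If $N$ were split, the regions over $\operatorname{int}U$ would be rationally acyclic. Then $H^3(T_U;\mathbb Q)=H^3(U;\mathbb Q)=0$, contrary to Proposition 8. So $N$ is symmetric.

Choose $\xi$ as in Proposition 11. Then $U$ is the union of the two balls $U_\xi$ and $-U_\xi$. By the Mayer–Vietoris sequence, their intersection has two components, both rationally acyclic. These are smooth compact domains in $S^3$, so each is bounded by a $2$-sphere and is a ball by Alexander's theorem. The antipodal map has no fixed points, so it interchanges them.

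The image of $U$ in $\mathbb RP^4$ is therefore a $4$-ball with one $1$-handle, that is, a tubular neighborhood of an embedded circle. This circle is noncontractible because $U$ is connected. Homotopic circles in a $4$-manifold are isotopic, so the circle is isotopic to a line. By uniqueness of tubular neighborhoods, $B$ is isotopic to the quadric.

Since $\nu$ is odd and injective, no hyperplane touches $B$ twice.

*The case $b_1(U;\mathbb Q)=0$.* Here $\chi(U)=1$ is odd, so $N$ is split. With $\xi$ as before, $U_\xi\cap U_{-\xi}$ is connected by the Mayer–Vietoris sequence. By van Kampen's theorem and Proposition 11, $\pi_1(U)$ is cyclic. Its order $m$ is finite, and $m\ge2$ by Proposition 10. Hence
$$H_1(N;\mathbb Z)\cong H_1(U;\mathbb Z)\oplus H^2(U;\mathbb Z)\cong(\mathbb Z/m)^2.$$

By (6), the regions over $O$ have $b_1=2$. So those over $\operatorname{int}U$ have $b_1=1$ and $b_2=0$, and $X_U$ is a torus bundle. Its base has finite fundamental group. By Proposition 8, $\pi_1(N)$ has a subgroup of finite index which is a quotient of $\mathbb Z^2$.

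In particular, $N$ is not aspherical. If $\pi_1(N)$ is infinite, the sphere theorem and Perelman's theorem [MT] give $N=\mathbb RP^3\#\mathbb RP^3$. Indeed, $H_1(N;\mathbb Z)$ is finite, and $\mathbb Z/2*\mathbb Z/2$ is the only nontrivial free product that is virtually abelian.

If $\pi_1(N)$ is finite, $N$ is a spherical space form [MT]. In the list of their fundamental groups [Mi], only the quaternionic groups $Q_{8j}$ have abelianization of the form $(\mathbb Z/m)^2$ with $m\ge2$.

In either case $m=2$, and $N$ is a circle bundle over $\mathbb RP^2$, with Euler number $0$ or $\pm2j$ respectively. We now use two published results.

- A circle bundle over a nonorientable surface embeds in $S^4$ only if it bounds a regular neighborhood of an embedding of that surface in $S^4$ (Crisp and Hillman [CH]).
- Every embedded $\mathbb RP^2\subset S^4$ has normal Euler number $\pm2$ (Massey [Ma]).

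Hence $B\cong N\cong S^3/Q_8$.

It remains to exclude double tangencies. Since $\nu$ is injective, a double tangency would mean $\nu(q_1)=-\nu(q_2)$. As $m=2$, the field $\mathbb K$ is $\mathbb F_2$. By Proposition 4, the nonzero class $\sigma'$ would be represented in both of the disjoint sets
$$\{g_{q_1}<0\}\cup\{q_1\}\qquad\text{and}\qquad\{g_{q_1}>0\}\cup\{q_2\}.$$
Its Poincaré dual in $H^1(N;\mathbb F_2)$ would then have square zero, and so would lift to $H^1(N;\mathbb Z/4)$. No nonzero class lifts, because $H_1(N;\mathbb Z)=(\mathbb Z/2)^2$, q.e.d.
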